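\documentclass[12pt]{amsart}
\usepackage{times}
\usepackage{amssymb,amsthm,amsmath,bm}
\usepackage[a4paper,margin=2.75cm]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{problem}[thm]{Problem}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\tH}{\tilde{H}}
\newcommand{\term}[1]{{\bf\em #1}}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\coind}{coind}
\DeclareMathOperator{\conn}{conn}
\DeclareMathOperator{\Hom}{Hom}

\title{Neighborhoods, minors, and the topological Hadwiger conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that if the neighborhood complex of a graph $G$ has non-zero homology in dimension $d$, then the complete graph on $d+2$ vertices is a minor of $G$. As a consequence, Hadwiger's conjecture becomes true when the chromatic number is replaced by Lov\'asz's topological lower bound, or by the stronger bound given by the $\ZZ_2$-index of the box complex: if such a bound equals $t$, then $G$ has a $K_t$ minor. This settles the topological relaxation of Hadwiger's conjecture studied by Simonyi and Zsb\'an and by Steiner, where the order previously guaranteed was $\lfloor t/2\rfloor+1$. The proof adapts the method by which Holmsen, Kim, and Lee detect minors in the homology of a nerve.
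\end{abstract}

\maketitle

\section{Introduction}\label{intro}

\subsection{The nerve of the neighborhoods}
Let $G$ be a finite simple graph with vertex set $V$, and write $\Gamma(v)$ for the set of neighbors of a vertex $v$. The \term{neighborhood complex} of $G$, introduced by Lov\'asz \cite{lovasz}, is the simplicial complex
\[N(G)=\{\emptyset\}\cup\{\sigma\subset V\;:\;\textstyle\bigcap_{v\in\sigma}\Gamma(v)\neq\emptyset\}.\]
Thus $N(G)$ is the nerve of the family of neighborhoods in $G$. For example, $N(K_{d+2})$ is the boundary of a simplex, a sphere of dimension $d$.

A $K_r$ \term{minor} in $G$ consists of $r$ disjoint non-empty vertex sets, called \term{branch sets}, such that each induces a connected subgraph and every two are joined by an edge. We write $K_r\prec G$ when $G$ has such a minor.

The idea that the homology of a nerve can force a complete minor is due to Holmsen, Kim, and Lee \cite{hkl}. They considered families of induced subgraphs of $G$ in which all non-empty intersections are connected. For $d\leq 3$ they proved that non-zero $d$-dimensional homology in the nerve of such a family implies $K_{d+2}\prec G$, and they conjectured the same for every $d$. Neighborhoods need not be connected, so their results and their conjecture do not apply to $N(G)$. We show that their method does apply, and that for neighborhoods it gives the exact answer in every dimension.

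\begin{thm}\label{main}
Let $G$ be a graph and let $d\geq 0$. If $N(G)$, or one of its induced subcomplexes, has non-zero reduced homology in dimension $d$ over some field, then $K_{d+2}\prec G$.
\end{thm}

Equivalently, the neighborhood complex of a $K_{d+2}$-minor-free graph is $d$-Leray over every field. The complete graphs show that the order of the minor cannot be increased.

\subsection{Hadwiger's conjecture and topological bounds}
Hadwiger \cite{hadwiger} conjectured in 1943 that $\chi(G)\geq t$ implies $K_t\prec G$. This is true for $t\leq 6$ (see \cite{rst}). A recent preprint \cite{openai} disproves the conjecture in general, even for the fractional chromatic number, while another \cite{thirty} shows that it holds up to a factor of $30$. It is therefore of interest to know which lower bounds on the chromatic number do force a complete minor of the same order.

The bounds we consider originate in Lov\'asz's proof of Kneser's conjecture. Say that $A\subset V$ is \term{complete} to $B\subset V$ if every vertex of $A$ is adjacent to every vertex of $B$. Let $B_0(G)$ be the complex on $V\times\{+,-\}$ whose faces are the sets $(A\times\{+\})\cup(B\times\{-\})$ with $A$ complete to $B$. The \term{box complex} $B(G)$ is the subcomplex of those faces for which $A,B\in N(G)$. Exchanging the signs is a free involution on both complexes. The \term{index} $\ind X$ of a $\ZZ_2$-space $X$ is the least $n$ for which there is an equivariant map $X\to\Sph^n$, and the \term{coindex} $\coind X$ is the greatest $n$ for which there is an equivariant map $\Sph^n\to X$. For a graph with at least one edge we have the hierarchy
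\begin{equation}\label{hierarchy}
\begin{split}
\chi(G)&\geq \ind B(G)+2\geq \ind B_0(G)+1\geq \coind B_0(G)+1\\
&\geq \coind B(G)+2\geq \conn N(G)+3,
\end{split}
\end{equation}
where $\conn$ denotes topological connectivity \cite{mz,st}. The last term is Lov\'asz's bound. A graph with $\coind B_0(G)+1\geq t$ is called \term{topologically $\bm t$-chromatic}.

Simonyi and Zsb\'an \cite{sz} proposed to study coloring conjectures, among them Hadwiger's conjecture and its odd variant, with such a bound in the place of $\chi(G)$. For Hadwiger's conjecture this asks whether every topologically $t$-chromatic graph has a $K_t$ minor. Such a graph contains $K_{\lfloor t/2\rfloor,\lceil t/2\rceil}$ as a subgraph \cite{clsw,st}, and hence has a complete minor of order $\lfloor t/2\rfloor+1$. Steiner \cite{steiner} proved that there is even an odd minor of this order. He also obtained a $K_t$ minor when $t$ is the Dol'nikov--K\v{r}\'{\i}\v{z} bound, a combinatorial quantity which is at most $\ind B_0(G)+1$ \cite{mz}. To our knowledge the factor $1/2$ has not been improved for any of the topological bounds in \eqref{hierarchy}. We remove it for all of them.

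\begin{thm}\label{tophad}
Let $G$ be a graph with at least one edge, and let $t=\ind B(G)+2$. Then $K_t\prec G$. In particular, every topologically $t$-chromatic graph has a $K_t$ minor.
\end{thm}

So Hadwiger's conjecture holds for every graph whose chromatic number equals one of the bounds in \eqref{hierarchy}. The proof also shows that a minor of order one less can be found on very few vertices.

\begin{thm}\label{small}
Let $G$ be a graph with at least one edge, and let $t=\ind B(G)+2$. Then $G$ has a $K_{t-1}$ minor in which every branch set has at most two vertices.
\end{thm}

Here $t-1$ cannot be replaced by $t$ for any $t\geq 3$ (Example \ref{sharp}). Theorem \ref{tophad} also gives a version of the Lyusternik--Shnirel'man theorem for minors (Corollary \ref{cover}).

\medskip

We take two tools from \cite{hkl}. One is to pass to a minimal family carrying the homology, so that the homology descends to every link \cite[Proposition 2.2]{hkl}. The other is to apply the Mayer--Vietoris sequence along a separator, as is done there for clique-sums \cite[Theorem 2.5]{hkl}. In \cite{hkl} the separators are supplied by Wagner's structure theorems, which are specific to small minors. Here the descent through links produces a $K_{d+1}$ minor on few vertices, and this minor serves as the separator. In the main case, Mayer--Vietoris shows that the remaining vertices form a connected set, which becomes the last branch set.

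\medskip

Section \ref{critical} develops the basic properties of minimal families. Section \ref{disjoint} treats the bipartite case, where we find a rooted minor. Section \ref{cliques} deals with clique separators and completes the proof of Theorem \ref{main}. Theorems \ref{tophad} and \ref{small} are deduced in Section \ref{bounds}, and Section \ref{final} lists what remains open.

\section{Properties of critical pairs}\label{critical}

In Sections \ref{critical}--\ref{cliques} we fix a field, and $\tH_i$ denotes reduced homology with coefficients in this field. We abbreviate $S\setminus\{v\}$ to $S-v$.

\subsection{Pairs and links}
For $S,T\subset V$, not necessarily disjoint, let
\[N(S,T)=\{\emptyset\}\cup\{\sigma\subset S\;:\;\sigma\subset\Gamma(t)\text{ for some }t\in T\}.\]
A vertex $t\in T$ with $\sigma\subset\Gamma(t)$ is a \term{witness} for $\sigma$. Every $N(S,T)$ is a subcomplex of $N(G)=N(V,V)$, and the induced subcomplexes of $N(G)$ are the complexes $N(S,V)$. By Dowker's theorem \cite{dowker}, which is a form of the nerve theorem,
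\begin{equation}\label{dowker}
\tH_i(N(S,T))\cong\tH_i(N(T,S))\quad\text{for all }i.
\end{equation}

\begin{lem}\label{size}
Let $d\geq0$ and suppose $\tH_d(N(S,T))\neq0$. Then $|S|\geq d+2$ and $|T|\geq d+2$. If $|T|=d+2$, then $N(T,S)$ is the boundary of the simplex on $T$, and $\tH_d(N(S,T))$ is one-dimensional.
\end{lem}

\begin{proof}
Among the complexes on at most $d+2$ vertices, only the boundary of the $(d+1)$-dimensional simplex has non-zero reduced homology in dimension $d$. Now use \eqref{dowker}.
\end{proof}

We write $(S',T')\subset(S,T)$ if $S'\subset S$ and $T'\subset T$.

\begin{definition}
Let $d\geq0$. The pair $(S,T)$ is \term{$\bm d$-critical} if $\tH_d(N(S,T))\neq0$, while $\tH_d(N(S',T'))=0$ for every other pair $(S',T')\subset(S,T)$.
\end{definition}

Every pair with $\tH_d(N(S,T))\neq 0$ contains a $d$-critical pair. By \eqref{dowker}, if $(S,T)$ is $d$-critical then so is $(T,S)$. The lemmas below may therefore be used with the roles of $S$ and $T$ exchanged.

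\begin{lem}\label{link}
Let $(S,T)$ be $d$-critical and let $v\in S$.
\begin{enumerate}
\item\label{l1} The vertex $v$ has a neighbor in $T$.
\item\label{l2} If $d\geq1$, then $(S-v,\,T\cap\Gamma(v))$ contains a $(d-1)$-critical pair. In particular, $v$ has at least $d+1$ neighbors in $T$.
\item\label{l3} For every $v'\in S-v$, some vertex of $T$ is adjacent to $v$ but not to $v'$.
\end{enumerate}
\end{lem}

\begin{proof}
If \eqref{l1} fails, then $N(S-v,T)=N(S,T)$. If \eqref{l3} fails, then $N(T,S-v)=N(T,S)$. Both contradict criticality.

For \eqref{l2}, the deletion of $v$ in $N(S,T)$ is $N(S-v,T)$, and the link of $v$ is $N(S-v,T\cap\Gamma(v))$. The star of $v$ is a cone, so the Mayer--Vietoris sequence for the deletion and the star contains
\[\tH_d(N(S-v,T))\to\tH_d(N(S,T))\to\tH_{d-1}(N(S-v,T\cap\Gamma(v))).\]
The first group is zero and the second is not. Hence the third is non-zero, and the bound on the number of neighbors follows from Lemma \ref{size}.
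\end{proof}

\subsection{Separations}
The next lemma restricts the ways in which the witnesses of a critical pair can be split.

\begin{lem}\label{split}
Let $(S,T)$ be $d$-critical, where $d\geq1$, and let $T=U\sqcup A_1\sqcup A_2$ with $A_1$ and $A_2$ non-empty. Suppose there is a vertex $u\in U$ such that
\[S\cap\Gamma(a_1)\cap\Gamma(a_2)\subset\Gamma(u)\quad\text{for all }a_1\in A_1\text{ and }a_2\in A_2.\]
Then the map $\tH_{d-1}(N(S,U))\to\tH_{d-1}(N(S,T))$ induced by inclusion has non-zero kernel. In particular, $|U|\geq d+1$.
\end{lem}

\begin{proof}
Put $P_i=N(S,U\cup A_i)$, so that $P_1\cup P_2=N(S,T)$. A face with witnesses in both $A_1$ and $A_2$ also has the witness $u$. Therefore $P_1\cap P_2=N(S,U)$. By criticality $\tH_d(P_1)=\tH_d(P_2)=0$, and we obtain the exact sequence
\[0\to\tH_d(N(S,T))\to\tH_{d-1}(N(S,U))\to\tH_{d-1}(P_1)\oplus\tH_{d-1}(P_2).\]
So some non-zero class in $\tH_{d-1}(N(S,U))$ vanishes in $P_1$, and hence in $N(S,T)$. The last assertion follows from Lemma \ref{size}.
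\end{proof}

\subsection{Removing the overlap}
Branch sets have to be disjoint, while $S$ and $T$ may overlap. We deal with this by taking links at the common vertices first.

\begin{lem}\label{peel}
Let $(S,T)$ be $d$-critical. Then there are an integer $0\leq j\leq d$, a clique $X\subset S\cap T$ with $|X|=j$, and a $(d-j)$-critical pair $(S',T')\subset(S\setminus X,T\setminus X)$ such that
\begin{enumerate}
\item $X$ is complete to $T'$, and
\item $j=d$ or $S'\cap T'=\emptyset$.
\end{enumerate}
\end{lem}

\begin{proof}
We use induction on $d$. If $d=0$ or $S\cap T=\emptyset$, take $X=\emptyset$ and $(S',T')=(S,T)$. Otherwise choose $x\in S\cap T$. By Lemma \ref{link} there is a $(d-1)$-critical pair $(S_1,T_1)\subset(S-x,T\cap\Gamma(x))$, and $x$ belongs to neither $S_1$ nor $T_1$. Let $X_1$ and $(S',T')$ be given by the induction hypothesis for $(S_1,T_1)$. Both $X_1$ and $T'$ are contained in $T_1\subset\Gamma(x)$. Hence $X=X_1\cup\{x\}$ and $(S',T')$ have the required properties.
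\end{proof}

\section{Rooted minors in disjoint pairs}\label{disjoint}

The clique in Lemma \ref{peel} extends any complete minor in $G[S'\cup T']$ whose branch sets all meet $T'$. In this section we find such a minor when the pair is disjoint.

\begin{thm}\label{rooted}
Let $(S,T)$ be $d$-critical, where $d\geq1$ and $S\cap T=\emptyset$. Then $G[S\cup T]$ has a $K_{d+2}$ minor in which every branch set meets $T$, and all branch sets but one have at most two vertices.
\end{thm}

\subsection{Ladders}
The small branch sets come from the following triangular pattern. Similar patterns underlie bounds on collapsibility, such as the one of Matou\v{s}ek and Tancer \cite{mt}.

\begin{lem}\label{ladder}
Let $(S,T)$ be $d$-critical. Then there are distinct vertices $y_0,\dots,y_d\in T$ and distinct vertices $u_0,\dots,u_d\in S$ such that $y_i$ is adjacent to $u_j$ whenever $i\leq j$.
\end{lem}

\begin{proof}
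For $d=0$ we only need an edge between $S$ and $T$, which exists by Lemmas \ref{size} and \ref{link}. Let $d\geq1$ and choose any $y_0\in T$. By Lemma \ref{link} there is a $(d-1)$-critical pair $(S',T')\subset(S\cap\Gamma(y_0),T-y_0)$. By induction it contains suitable vertices $y_1,\dots,y_d$ and $u_1,\dots,u_d$. Since $|S'|\geq d+1$ by Lemma \ref{size}, we can choose $u_0\in S'$ different from $u_1,\dots,u_d$.
\end{proof}

\subsection{Proof of Theorem \ref{rooted}}
Take the vertices given by Lemma \ref{ladder}, and put
\[B_0=\{y_0\},\qquad B_i=\{y_i,u_i\}\quad(1\leq i\leq d).\]
These sets are connected, and they are pairwise disjoint because $S\cap T=\emptyset$. For $i<j$ the edge $y_iu_j$ joins $B_i$ to $B_j$. Let
\[Y=\{y_0,\dots,y_d\},\qquad U=\{u_1,\dots,u_d\},\qquad W=(S\setminus U)\cup(T\setminus Y).\]
We show that $W$ can serve as the last branch set.

By Lemma \ref{size} we have $|T|\geq d+2>|Y|$, so $W$ meets $T$. By Lemma \ref{link}, every vertex of $T$ has at least $d+1$ neighbors in $S$. Since $|U|=d$, it follows that
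\begin{equation}\label{outside}
\text{every vertex of $T$ has a neighbor in $S\setminus U$.}
\end{equation}
In particular each $y_i$ has a neighbor in $W$.

It remains to prove that $G[W]$ is connected. Suppose $W=W_1\sqcup W_2$, where both parts are non-empty and no edge joins them. By \eqref{outside}, both $A_1=S\cap W_1$ and $A_2=S\cap W_2$ are non-empty, and we have $S=U\sqcup A_1\sqcup A_2$. A common neighbor of $a_1\in A_1$ and $a_2\in A_2$ cannot lie in $W$. Therefore
\[T\cap\Gamma(a_1)\cap\Gamma(a_2)\subset Y\subset\Gamma(u_d).\]
As $d\geq1$, the vertex $u_d$ belongs to $U$. Lemma \ref{split}, applied to the $d$-critical pair $(T,S)$, now gives $|U|\geq d+1$. This is a contradiction. \qed

\begin{example}\label{bowtie}
Disjointness is needed in Theorem \ref{rooted}. Let $G$ consist of two triangles $xab$ and $xce$ sharing the vertex $x$, and take $S=\{x,b,c\}$ and $T=\{x,a,e\}$. Then $N(S,T)$ is the boundary of a triangle, and the pair is $1$-critical. Since $x$ separates $a$ from $e$, no $K_3$ minor has all of its branch sets meeting $T$. For this pair Lemma \ref{peel} ends with $j=d$, which is the case we consider next.
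\end{example}

\section{Clique separators}\label{cliques}

\subsection{The cycle of a clique}
Let $K$ be a clique on $d+1$ vertices, where $d\geq1$. For each $y\in K$ the set $K-y$ has the witness $y$. So the boundary $\partial K$ of the simplex on $K$, with either orientation, is a reduced $(d-1)$-cycle in $N(G)$.

If $G$ has no $K_{d+2}$ minor, then no component of $G-K$ has neighbors at all the vertices of $K$. In this situation we choose, for each component $C$ of $G-K$, a vertex
\begin{equation}\label{missed}
y_C\in K\quad\text{which has no neighbor in }C.
\end{equation}

\begin{lem}\label{essential}
Let $d\geq1$, let $G$ be a graph without a $K_{d+2}$ minor, and let $K$ be a clique on $d+1$ vertices. Then the class of $\partial K$ in $\tH_{d-1}(N(G))$ is non-zero.
\end{lem}

\begin{proof}
We use induction on $|V|$, and distinguish two cases.

\medskip

\noindent{\bf Case 1:} $G-K$ has at most one component. By \eqref{missed} there is a vertex $y\in K$ with $\Gamma(y)=K-y$. If $y$ is the only witness for $K-y$, then $K-y$ is a maximal face of $N(G)$. This face occurs in $\partial K$, so $\partial K$ is not a boundary.

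Otherwise $K-y$ has a witness $y'\neq y$, and $y'\notin K$. We use the familiar operation of folding $y$ onto $y'$. Since $\Gamma(y)\subset\Gamma(y')$, sending $y$ to $y'$ and fixing all other vertices is a graph homomorphism $G\to G-y$. It induces a simplicial map $N(G)\to N(G-y)$ which takes $\partial K$ to $\pm\partial K'$, where $K'$ is the clique $(K-y)\cup\{y'\}$. By induction $\partial K'$ is not a boundary in $N(G-y)$, so $\partial K$ is not a boundary in $N(G)$.

\medskip

\noindent{\bf Case 2:} $G-K$ has at least two components. Let $C$ be the vertex set of one of them, and put
\[V_1=K\cup C,\qquad V_2=V\setminus C,\qquad P_i=N(V,V_i).\]
Then $P_1\cup P_2=N(G)$. A face with one witness in $C$ and another outside $K\cup C$ is contained in $K-y_C$, so it also has the witness $y_C$. Hence $P_1\cap P_2=N(V,K)$. This complex contains the cycle $\partial K$, and $\tH_{d-1}(P_1\cap P_2)$ has dimension at most one by Lemma \ref{size}.

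Define $r_i:V\to V_i$ by fixing $V_i$ and sending every component $C'$ of $G-K$ that lies outside $V_i$ to the vertex $y_{C'}$. If a vertex $t\in V_i$ has a neighbor in such a component $C'$, then $t\in K-y_{C'}$, so $t$ is adjacent to $y_{C'}$. Thus $r_i(\Gamma(t))\subset\Gamma(t)\cap V_i$ for all $t\in V_i$, and $r_i$ is a simplicial map $P_i\to N(G[V_i])$ which fixes $\partial K$. By induction, the class $z_i$ of $\partial K$ in $\tH_{d-1}(P_i)$ is non-zero for $i=1,2$.

It follows that $\partial K$ generates $\tH_{d-1}(P_1\cap P_2)$. By the Mayer--Vietoris sequence, the kernel of
\[\tH_{d-1}(P_1)\oplus\tH_{d-1}(P_2)\to\tH_{d-1}(N(G))\]
is the line spanned by $(z_1,-z_2)$. This line does not contain $(z_1,0)$, whose image is the class of $\partial K$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
We prove the following statement, of which Theorem \ref{main} is the case $T=V$.

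\begin{thm}\label{pairs}
Let $d\geq0$, and suppose $\tH_d(N(S,T))\neq0$ for some $S,T\subset V$. Then the following hold.
\begin{enumerate}
\item\label{p1} $G$ has a $K_{d+1}$ minor in which every branch set has at most two vertices.
\item\label{p2} $K_{d+2}\prec G$.
\end{enumerate}
\end{thm}

\begin{proof}
If $d=0$, then $G$ has an edge and both statements hold. So let $d\geq1$. We may assume that $(S,T)$ is $d$-critical. Let $j$, $X$, and $(S',T')$ be given by Lemma \ref{peel}.

\medskip

\noindent{\bf Case 1:} $j<d$. Then $S'\cap T'=\emptyset$, and Theorem \ref{rooted} gives a $K_{d-j+2}$ minor in $G[S'\cup T']$ whose branch sets all meet $T'$. The clique $X$ is disjoint from $S'\cup T'$ and complete to $T'$. Adding its $j$ vertices as further branch sets gives a $K_{d+2}$ minor in which all branch sets but one have at most two vertices. This proves \eqref{p1} and \eqref{p2}.

\medskip

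\noindent{\bf Case 2:} $j=d$. Now $(S',T')$ is $0$-critical. By Lemmas \ref{size} and \ref{link} there are distinct vertices $w,w'\in T'$ and a vertex $v\in S'$ adjacent to $w$. The set
\[K=X\cup\{w\}\subset T\]
is a clique on $d+1$ vertices, which proves \eqref{p1}. Suppose that \eqref{p2} fails, so that \eqref{missed} and Lemma \ref{essential} are available.

Let $C$ be the component of $G-K$ containing $w'$. Since $w'$ is complete to $X$, we have $y_C=w$. The vertex $v$ is not in $K$ and is adjacent to $w$, so it lies in a component $C'\neq C$. The vertex $y=y_{C'}$ is then different from $w$, and therefore $y\in X\subset S$. By Lemma \ref{link}\eqref{l3}, applied to the pair $(S,T)$, some vertex $t\in T$ is adjacent to $v$ but not to $y$. We have $t\neq y$ because $y$ has no neighbor in $C'$, and $t\notin K-y$ because $K$ is a clique. Hence $t\in C'$.

This shows that in the partition
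\[T=K\sqcup A_1\sqcup A_2,\qquad A_1=T\cap C,\qquad A_2=T\setminus(K\cup C),\]
both $A_1$ and $A_2$ are non-empty. A common neighbor of $a_1\in A_1$ and $a_2\in A_2$ belongs to $K-y_C=X$, and so it is adjacent to $w$. By Lemma \ref{split}, the map
\begin{equation}\label{kernel}
\tH_{d-1}(N(S,K))\to\tH_{d-1}(N(S,T))
\end{equation}
has non-zero kernel.

In particular $\tH_{d-1}(N(S,K))\neq0$. As $|K|=d+1$, Lemma \ref{size} shows that this group is one-dimensional and that $N(K,S)$ is the boundary of the simplex on $K$. So the face $X$ has a witness $s\in S$, and
\[K'=X\cup\{s\}\subset S\]
is a clique on $d+1$ vertices. The cycle $\partial K'$ lies in $N(S,K)$: the face $K'-x$ has the witness $x$ for each $x\in X$, and the face $X$ has the witness $w$. By Lemma \ref{essential}, $\partial K'$ is not a boundary in $N(G)$, and hence not in the subcomplex $N(S,T)$. Thus \eqref{kernel} is a non-zero map on a one-dimensional space. It is therefore injective, which is a contradiction.
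\end{proof}

\section{Topological bounds on the chromatic number}\label{bounds}

\subsection{From the index to homology}
We use two standard facts about box complexes. The complex $B(G)$ is homotopy equivalent to $N(G)$ \cite{clsw,mz}, and a graph homomorphism $H\to G$ induces an equivariant simplicial map $B(H)\to B(G)$. The following lemma is a routine application of equivariant obstruction theory, and we include a proof for completeness.

\begin{lem}\label{obstruction}
Let $X$ be a finite simplicial complex with a free simplicial involution, and let $n\geq1$. If $H_i(X;\ZZ_p)=0$ for all primes $p$ and all $i>n$, then $\ind X\leq n$.
\end{lem}

\begin{proof}
The integral homology of $X$ is finitely generated. By the universal coefficient theorem, $H_i(X;\ZZ)=0$ for $i>n$ and $H_n(X;\ZZ)$ is free. Consequently $H^i(X;A)=0$ for all $i>n$ and every abelian group $A$.

Let $\Lambda$ be the integral group ring of $\ZZ_2$. For a $\Lambda$-module $M$, let $\mathcal H^i(M)$ be the cohomology of $\Hom_\Lambda(C_*(X),M)$. We claim that $\mathcal H^i(M)=0$ for all $M$ and all $i>n$. This is clear for $i>\dim X$, and we proceed by descending induction on $i$. Let $M'$ be the kernel of the surjection $\Lambda\otimes_\ZZ M\to M$. Since $C_*(X)$ is free over $\Lambda$, there is an exact sequence
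\[\mathcal H^i(\Lambda\otimes_\ZZ M)\to\mathcal H^i(M)\to\mathcal H^{i+1}(M').\]
The first group is isomorphic to $H^i(X;M)$, which is zero, and the last is zero by induction. This proves the claim.

The sphere $\Sph^n$ is $(n-1)$-connected, so the $n$-skeleton of $X$ has an equivariant map to $\Sph^n$. Suppose we have such a map on the $i$-skeleton, where $i\geq n$. Since $\Sph^n$ is a simple space, there is an obstruction class in $\mathcal H^{i+1}(\pi_i(\Sph^n))$ which vanishes exactly when the restriction of the map to the $(i-1)$-skeleton extends equivariantly to the $(i+1)$-skeleton \cite[Section II.3]{dieck}. All these groups are zero, so we obtain an equivariant map $X\to\Sph^n$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{tophad} and \ref{small}]
Let $t=\ind B(G)+2$. If $t=2$, both theorems follow from the existence of an edge. If $t=3$, then $\chi(G)\geq3$ by \eqref{hierarchy}, so $G$ contains a cycle and again both theorems hold.

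Let $t\geq4$. Since $\ind B(G)>t-3\geq1$, Lemma \ref{obstruction} gives a prime $p$ and an integer $d\geq t-2$ such that
\[\tH_d(N(G);\ZZ_p)\cong\tH_d(B(G);\ZZ_p)\neq0.\]
Now apply Theorem \ref{pairs} with $S=T=V$. The statement about topologically $t$-chromatic graphs follows from \eqref{hierarchy}.
\end{proof}

\begin{example}\label{sharp}
Let $t\geq3$, and let $G$ be obtained from the cycle $C_7$ by adding $t-3$ vertices, each adjacent to all other vertices. The complex $N(C_7)$ is a circle. Adding a vertex adjacent to all of a graph $H$ replaces $N(H)$ by the union of a cone over $N(H)$ and the full simplex on $V(H)$, and these meet in $N(H)$. Up to homotopy this is a suspension, so $N(G)\simeq\Sph^{t-2}$. As $\chi(G)=t$, all the bounds in \eqref{hierarchy} equal $t$.

In a $K_t$ minor of $G$, at least three branch sets lie in $C_7$, and together they must cover the whole cycle. So one of them has more than two vertices, and Theorem \ref{small} is best possible.
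\end{example}

\subsection{Homomorphic images and coverings of spheres}
A homomorphism can destroy complete minors, but it cannot decrease the index of the box complex. Theorem \ref{tophad} therefore applies to all homomorphic images of a graph at once. For instance, let $KG(n,k)$ be the Kneser graph, whose vertices are the $k$-element subsets of an $n$-element set, with disjoint sets adjacent. Lov\'asz \cite{lovasz} proved that $\conn N(KG(n,k))+3\geq n-2k+2$ for $n\geq 2k$, and this gives the following strengthening of Kneser's conjecture.

\begin{cor}
Let $n\geq2k\geq 2$. If there is a homomorphism $KG(n,k)\to G$, then $K_{n-2k+2}\prec G$.
\end{cor}

The Lyusternik--Shnirel'man theorem says that at least $n+2$ open sets are needed to cover $\Sph^n$ if none of them contains a pair of antipodal points. When more sets are used, they can be merged into $n+2$ groups in the following sense.

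\begin{cor}\label{cover}
Let $U_1,\dots,U_m$ be open sets which cover $\Sph^n$, none of which contains a pair of antipodal points. Let $G$ be the graph on $\{1,\dots,m\}$ in which $i$ and $j$ are adjacent if $U_i\cap(-U_j)\neq\emptyset$. Then $K_{n+2}\prec G$.
\end{cor}

\begin{proof}
Let $\varphi_1,\dots,\varphi_m$ be a partition of unity subordinate to the cover. For $x\in\Sph^n$, the sets $\{i:\varphi_i(x)>0\}$ and $\{j:\varphi_j(-x)>0\}$ are non-empty and complete to each other. Hence
\[x\mapsto\tfrac12\textstyle\sum_i\varphi_i(x)\,(i,+)+\tfrac12\sum_j\varphi_j(-x)\,(j,-)\]
is an equivariant map $\Sph^n\to B(G)$. By the Borsuk--Ulam theorem $\ind B(G)\geq n$, and Theorem \ref{tophad} applies.
\end{proof}

\section{Concluding remarks}\label{final}

\subsection{Odd minors}
The minors we construct need not be odd, and the odd version of the problem is not settled here.

\begin{problem}[see \cite{sz,steiner}]
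Does every topologically $t$-chromatic graph contain $K_t$ as an odd minor?
\end{problem}

Non-vanishing homology is not enough for this. The graph obtained from $K_{d+2,d+2}$ by deleting a perfect matching is bipartite, so it has no odd $K_3$ minor, yet its neighborhood complex consists of two spheres of dimension $d$. A proof would have to make further use of the involution.

\subsection{Combinatorial refinements of the index}
Steiner's bound $\lfloor t/2\rfloor+1$ remains valid for the cross-index bound and the zigzag number \cite{steiner}. These are combinatorial parameters which lie between $\ind B(G)+2$ and $\chi(G)$. They are not known to us to force homology in dimension at least $t-2$, and we do not know whether Theorem \ref{tophad} extends to them.

\subsection{Connected covers}
Theorem \ref{main} does not resolve the conjecture of \cite{hkl}. Our argument uses the fact that each set in the family is the neighborhood of a vertex, so that a single vertex can join many branch sets. It would be interesting to find a substitute for Lemma \ref{ladder} for families of subgraphs with connected intersections.

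\end{document}
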